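# KAM for the nonlinear Schrödinger equation with a constant magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cubic Schrödinger equation on the plane with a constant magnetic field and a decaying electric potential. For every $n$ and every potential in an open dense set, we construct Cantor families of linearly stable quasi-periodic solutions with $n$ frequencies. No external parameter or symmetry is used. We also prove that the Landau Hamiltonian with a small decaying quasi-periodic potential is reducible for most frequencies. Both results come from an abstract KAM theorem whose normal frequencies may have infinite multiplicity and infinitely many accumulation points. The key is a Schatten class condition on a time average of the Hessian.

## 1. Introduction

We consider the equation
$$\mathrm iu_t=H_0u+V(x)u+\varsigma|u|^2u,\qquad x\in\mathbb R^2,\quad \varsigma=\pm1,\tag{1.1}$$
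where $V$ is a real decaying potential and
$$H_0=\tfrac12(D^2+1),\qquad D=-\mathrm i\nabla-\tfrac12(-x_2,x_1)$$
is the Landau Hamiltonian. With $H_V=H_0+V$, the equation reads $\mathrm iu_t=\partial H/\partial\bar u$ for
$$H=\int_{\mathbb R^2}\Big(\bar u\,H_Vu+\frac\varsigma2|u|^4\Big)dx .$$
The spectrum of $H_0$ consists of the Landau levels $1,2,3,\dots$, each of infinite multiplicity. The potential splits the levels into clusters, which in general contain infinitely many eigenvalues. We construct quasi-periodic solutions with the amplitudes as the only parameters.

KAM theory for PDEs goes back to Kuksin [14] and Wayne [18], and Kuksin and Pöschel [15] showed how to extract the parameters from the amplitudes. In higher dimension the main obstacle is the multiplicity of the normal frequencies. Bourgain [5] avoided the second Melnikov conditions, at the price of linear stability. Eliasson and Kuksin [6] recovered these conditions on $\mathbb T^d$.

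For the harmonic oscillator, Grébert and Thomann [12] controlled the small divisors through the decay of the Hessian. Grébert and Paturel [10, 11] extended this to clusters of polynomially growing size. Liu, Qi and Shi [16] treated the nonlinear oscillator on $\mathbb R^d$, where the gradient is merely bounded, by using a Hessian class that contains the tensor products created by Poisson brackets. In all these works each cluster is finite. Yuan [19] allowed the normal frequencies to converge to one finite limit point, for regularizing perturbations.

Less is known for the Landau Hamiltonian. Bambusi, Grébert, Maspero, Robert and Villegas-Blas [3] applied KAM theory to a modulated uniform field. There the Hamiltonian is quadratic in position and momentum, so the problem reduces to a finite dimensional one. Gérard, Germain and Thomann [8] obtained KAM tori for a perturbed lowest Landau level equation, in which an added linear term removes the degeneracy. For radial $V$, a rotating frame turns (1.1) into an equation with a harmonic trap, but a non-radial $V$ becomes time dependent in that frame. To our knowledge, neither KAM tori for (1.1) with non-radial $V$ nor reducibility of $H_0$ under general decaying quasi-periodic potentials have been obtained before. We prove both.

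The difficulty is that every cluster is infinite, there are infinitely many clusters, and the nonlinearity is not regularizing. Matrix norms that count the dimension of the blocks are therefore unavailable. We use no blocks at all. For a self-adjoint $B$ and a bounded $L$, put
$$\Gamma_BL=\int_0^\infty e^{-t}e^{\mathrm itB}Le^{-\mathrm itB}\,dt.\tag{1.2}$$
We require that this average of the linearized vector field, along the unperturbed flow, lie in a Schatten class $\mathfrak S_p$. The condition has three consequences.

1. The quadratic part of the solution of the homological equation lies in $\mathfrak S_p$ itself. Since $\mathfrak S_p$ is an ideal containing the rank one operators, the condition survives the iteration.
2. Every normal form operator $A$ satisfies $e^{2\pi\mathrm iA}-I\in\mathfrak S_p$. The singular values of this one operator control all the small divisors.
3. For (1.1), the condition follows from a Strichartz estimate in Schatten spaces.

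Several tools are borrowed. The function spaces, with a bounded gradient and a separately controlled Hessian, are modelled on [10, 16]. The nonlinear homological equation is that of [6], and the integral formula for Sylvester equations is due to Bhatia, Davis and McIntosh [4]. Cutting off the frequencies near a limit point appears in [19]. Compactness of a difference of monodromy operators was used for the Landau Hamiltonian at resonant periods in [1]. The Strichartz estimate is of the type found in [7, 17].

Section 2 states the results. Section 3 contains the operator estimates, and Section 4 treats brackets and flows. The abstract theorem is proved in Sections 5–7 and applied in Section 8. The Appendix contains two estimates for $H_0$.

## 2. Main results

### 2.1. An abstract KAM theorem

Fix $2\le p<\infty$ and write $\|\cdot\|_p$ for the norm of $\mathfrak S_p$. Let $T=\operatorname{diag}(\Omega_l)_{l\ge1}$ act on $\ell^2$, with
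$$\Omega_l\ge1,\qquad \sum_l\operatorname{dist}(\Omega_l,\mathbb Z)^p<\infty.\tag{2.1}$$
Nothing is assumed about the growth, separation or multiplicity of the $\Omega_l$.

Let $X_0=\ell^2\times\ell^2$ and $X_1=D(T)\times D(T)$, with elements $\zeta=(z,w)$ and $\|\zeta\|_1^2=\|Tz\|^2+\|Tw\|^2$. The pairing $\langle\cdot,\cdot\rangle$ is complex bilinear, and $L^t$ is the corresponding transpose. Set $\mathcal J(z,w)=(-\mathrm iw,\mathrm iz)$. For a self-adjoint $A$, write $\mathbf A=\operatorname{diag}(A,-\bar A)$ and
$$\Sigma(A)=\big\{\alpha+\beta+l:\ \alpha,\beta\in\operatorname{spec}A\cup(-\operatorname{spec}A)\cup\{0\},\ l\in\mathbb Z\big\}.$$

Let $\mathcal B$ be the algebra of bounded operators $L$ on $X_0$ such that $L$ and $L^t$ are bounded on $X_1$. Its norm is the largest of the three operator norms. Define subspaces $\mathcal M$ and $\mathcal M^+$ by the finiteness of
$$|L|_{\mathcal M}=\|L\|_{\mathcal B}+\|\Gamma_{\mathbf T}L\|_p,\qquad |L|_+=\|L\|_{\mathcal B}+\|L\|_p .$$

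We work on the domains
$$\mathcal O(\sigma,\mu)=\{(\theta,r,\zeta)\in(\mathbb C/2\pi\mathbb Z)^n\times\mathbb C^n\times X_1:\ |\operatorname{Im}\theta|<\sigma,\ |r|<\mu,\ \|\zeta\|_1<\mu\},$$
with $\frac18\le\mu\le\frac12$. Here $\mathbb C^n$ has the maximum norm, while $|k|=\sum|k_j|$ for $k\in\mathbb Z^n$. Writing $\nabla=\nabla_\zeta$, the Hamiltonian vector field of $f$ is $X_f=(\partial_rf,-\partial_\theta f,\mathcal J\nabla f)$. A function is *real* if it takes real values when $\theta,r$ are real and $w=\bar z$.

If $f$, $\nabla f$ and $\mathcal J\nabla^2f$ are holomorphic with values in $\mathbb C$, $X_1$ and $\mathcal M$, we put
$$[f]_{\sigma,\mu}=\sup_{\mathcal O(\sigma,\mu)}\big(|f|+\|\nabla f\|_1+|\mathcal J\nabla^2f|_{\mathcal M}\big).$$
The *jet* of $f$ is its Taylor polynomial
$$f^T=f_\theta(\theta)+f_r(\theta)\cdot r+\langle f_\zeta(\theta),\zeta\rangle+\tfrac12\langle f_{\zeta\zeta}(\theta)\zeta,\zeta\rangle$$
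at $r=\zeta=0$, and $f^H=f-f^T$. For a jet, $[\,\cdot\,]_{\sigma,\mu}$ is equivalent to the supremum of the norms of its four coefficients. Cauchy's estimate gives $[f^T]_{\sigma,\mu}\le C[f]_{\sigma,\mu}$.

Hamiltonians depend on a parameter $\rho$ in a compact set $\mathcal D\subset\mathbb R^n$. **The norm of a parameter dependent object is its supremum over $\rho$ plus its Lipschitz constant in $\rho$**, for the Euclidean distance. Only the transformations $\Phi$ are estimated at fixed $\rho$. We discard additive constants in Hamiltonians. A *normal form* is
$$h=\omega(\rho)\cdot r+\langle A(\rho)z,w\rangle,\qquad A=T+N(\rho),$$
with $\omega$ real, $N$ self-adjoint and $\mathbf N\in\mathcal M$.

**Theorem 2.1.** *Let $h$ be a normal form and $f$ a real Hamiltonian, and assume the following.*

**(A1)** *$|\omega|+|\mathbf N|_{\mathcal M}\le M$ and $A\ge1$.*

**(A2)** *Let $\Lambda$ be the Lipschitz constant of $N$ in the operator norm of $\ell^2$. There is $0<\gamma\le1$ such that each $k\in\mathbb Z^n\setminus\{0\}$ satisfies one of these conditions:*

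- *(a) $\operatorname{dist}(k\cdot\omega,\Sigma(A))\ge\gamma|k|$ on $\mathcal D$;*
- *(b) for some Euclidean unit vector $v$, we have $k\cdot(\omega(\rho+tv)-\omega(\rho))\ge(\gamma|k|+2\Lambda)t$ whenever $t>0$ and $\rho,\rho+tv\in\mathcal D$.*

**(A3)** *$[f]_{\sigma,1/4}\le\frac12$ for some $0<\sigma\le1$.*

*There are $b=b(n,p)$ and $\varepsilon_*=\varepsilon_*(n,p,T,M,\sigma,\operatorname{diam}\mathcal D)>0$ with the following property. If*
$$[f^T]_{\sigma,1/4}\le\varepsilon\le\varepsilon_*\gamma^b,$$
*then there is a compact set $\mathcal D_*\subset\mathcal D$ with $\operatorname{meas}(\mathcal D\setminus\mathcal D_*)\le\varepsilon^{1/b}$. For $\rho\in\mathcal D_*$ there is a real analytic symplectic map $\Phi:\mathcal O(\sigma/2,1/8)\to\mathcal O(\sigma,1/4)$ such that*
$$(h+f)\circ\Phi=\omega_*\cdot r+\langle(T+N_*)z,w\rangle+f_*,\qquad f_*^T=0.\tag{2.2}$$
*Here $N_*$ is self-adjoint, $k\cdot\omega_*\notin\mathbb Z$ for $k\ne0$, and*
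$$\|\Phi-\mathrm{id}\|+\|D\Phi-I\|+|\omega_*-\omega|+|\mathbf N_*-\mathbf N|_{\mathcal M}\le\varepsilon^{1/2}.$$
*The curves $t\mapsto\Phi(\theta+\omega_*t,0,0)$ solve the Hamiltonian system of $h+f$.*

As usual, a torus with a normal form (2.2) is called *linearly stable*. On $r=0$ its normal variational equation is $\mathrm i\dot z=(T+N_*)z$, whose solutions are bounded in $\ell^2$ and in $D(T)$.

### 2.2. Application to the nonlinear equation

Fix $2\le q<\infty$ and $p=2q$. Let $\mathcal V$ be the Banach space of real functions in $L^q(\mathbb R^2)\cap L^\infty(\mathbb R^2)$. Any power decay is covered by taking $q$ large. Let $\mathcal H=D(H_0)$, with norm $\|H_0u\|_{L^2}$.

Let $\psi_1,\dots,\psi_n$ be orthonormal eigenfunctions of $H_V$, with eigenvalues $\lambda=(\lambda_1,\dots,\lambda_n)$. Denote by $H_V'$ the restriction of $H_V$ to their orthogonal complement, and put
$$G_{jl}=(2-\delta_{jl})\int|\psi_j|^2|\psi_l|^2dx,\qquad \Psi=\Big\|\sum_j|\psi_j|^2\Big\|_{L^\infty},\qquad K_0=160\lceil3b\rceil .$$
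We call the $n$-tuple *admissible* if $\det G\neq0$ and, for some integer $K>\max\{K_0,\,10\sqrt n\,\|G^{-1}\|\Psi\}$,
$$k\cdot\lambda\notin\Sigma(H_V')\qquad\text{for }0<|k|\le K.\tag{2.3}$$

**Theorem 2.2.** *Let $V\in\mathcal V$ and let $(\psi_1,\dots,\psi_n)$ be admissible. For all small $\nu>0$ there is a compact set $\mathcal D_\nu\subset[1,2]^n$ with $\operatorname{meas}([1,2]^n\setminus\mathcal D_\nu)\le\nu^2$ such that the following holds. For each $\xi\in\mathcal D_\nu$, equation (1.1) has a linearly stable invariant torus filled with solutions $u(t)=U(\theta+\omega t)$. The map $U:\mathbb T^n\to\mathcal H$ is an analytic embedding, the numbers $1,\omega_1,\dots,\omega_n$ are rationally independent, and*
$$\Big\|U(\theta)-\sum_j\sqrt{\nu\xi_j}\,e^{-\mathrm i\theta_j}\psi_j\Big\|_{\mathcal H}\le\nu,\qquad|\omega-\lambda-\varsigma\nu G\xi|\le\nu^{3/2}.$$

**Theorem 2.3.** *For every $n$, the potentials that have an admissible $n$-tuple form an open dense subset of $\mathcal V$. Hence, for a residual set of $V\in\mathcal V$, equation (1.1) has linearly stable invariant tori of every finite dimension, arbitrarily close to zero.*

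**Remark 2.1.** The potential need not be small or smooth. Theorem 2.3 does not claim that every tuple of eigenfunctions of a generic potential is admissible.

### 2.3. Application to reducibility

**Theorem 2.4.** *Let $V\in\mathcal V$ be arbitrary, and let $\theta\mapsto W(\theta,\cdot)$ be real analytic from $\mathbb T^n$ to $\mathcal V\cap W^{2,\infty}$. Let $\mathcal D\subset\mathbb R^n$ be a compact box. For small $\varepsilon>0$, and for $\omega\in\mathcal D$ outside a set of measure $O(\varepsilon^{1/b})$, the equation*
$$\mathrm iu_t=\big(H_V+\varepsilon W(\omega t,x)\big)u\tag{2.4}$$
*is reducible. More precisely, there are unitary operators $\mathcal U(\theta)$ on $L^2$, analytic in $\theta$, with $\|\mathcal U(\theta)-I\|_{\mathcal L(\mathcal H)}\le C\varepsilon^{1/2}$, such that $u=\mathcal U(\omega t)v$ turns (2.4) into $\mathrm iv_t=H_*v$. The operator $H_*$ is self-adjoint with domain $\mathcal H$ and has pure point spectrum.*

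*In particular, solutions with data in $\mathcal H$ are almost periodic and satisfy $\sup_t\|u(t)\|_{\mathcal H}\le C\|u(0)\|_{\mathcal H}$.*

## 3. Estimates on operator norms

Commutators with an unbounded operator are understood as forms on its domain, and operator integrals are weak integrals. In Sections 3–5 the constants $C$ depend only on $n,p,T,M$. In particular they do not depend on $\sigma$.

**Lemma 3.1.** *Let $B$ be self-adjoint, $N$ bounded and self-adjoint, and $L$ bounded.*

1. *The operator $R=\Gamma_BL$ is the unique bounded solution of $R-\mathrm i[B,R]=L$, and $\|R\|_p\le\|L\|_p$.*
2. *$\|\Gamma_{B+N}L\|_p\le(1+2\|N\|)\|\Gamma_BL\|_p$.*
3. *$\|e^{\mathrm it(B+N)}-e^{\mathrm itB}\|_p\le\big(2+|t|(1+\|N\|)\big)\|\Gamma_BN\|_p$.*

*Proof.* (1) Integration by parts in (1.2) gives the equation. Conversely, if $R$ solves it, integrating the derivative of $e^{-t}e^{\mathrm itB}Re^{-\mathrm itB}$ over $(0,\infty)$ gives $R=\Gamma_BL$. The bound follows from the unitary invariance of $\|\cdot\|_p$.

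(2) For $R=\Gamma_BL$ we have $R-\mathrm i[B+N,R]=L-\mathrm i[N,R]$. Hence $\Gamma_{B+N}L=R+\mathrm i\Gamma_{B+N}[N,R]$.

(3) Put $A=B+N$ and $R=\Gamma_BN$. By (1),
$$\frac d{ds}\,e^{\mathrm isA}Re^{-\mathrm isB}=e^{\mathrm isA}(R-N+\mathrm iNR)e^{-\mathrm isB}.$$
Duhamel's formula then gives
$$e^{\mathrm itA}e^{-\mathrm itB}-I=\mathrm i\int_0^te^{\mathrm isA}Ne^{-\mathrm isB}ds=\mathrm i\int_0^te^{\mathrm isA}(R+\mathrm iNR)e^{-\mathrm isB}ds-\mathrm i\Big[e^{\mathrm isA}Re^{-\mathrm isB}\Big]_0^t,$$
and the bound follows. ∎

The group $e^{\mathrm it\mathbf T}$ is isometric on $X_0$ and $X_1$, and $\mathfrak S_p$ is an ideal. Therefore
$$\begin{gathered}|L|_{\mathcal M}\le|L|_+=|L^t|_+,\qquad|\Gamma_{\mathbf T}L|_+\le|L|_{\mathcal M},\\ |BL|_+,\ |LB|_+\le\|B\|_{\mathcal B}|L|_+,\qquad|\zeta\otimes\zeta'|_+\le2\|\zeta\|_1\|\zeta'\|_1 .\end{gathered}\tag{3.1}$$
Moreover, by (2.1) and Lemma 3.1(3),
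$$\|e^{2\pi\mathrm iA}-I\|_p\le C\qquad\text{if }A=T+N,\ |\mathbf N|_{\mathcal M}\le2M.\tag{3.2}$$

The next lemma replaces the usual labelling of eigenvalues cluster by cluster.

**Lemma 3.2.** *Let $A$ be self-adjoint with $e^{2\pi\mathrm iA}-I\in\mathfrak S_p$. Define $d_l(A)\in[0,\frac12]$ by requiring that $2\sin\pi d_l(A)$ be the $l$-th singular value of $e^{2\pi\mathrm iA}-I$, and put $d_\infty=0$. Then $A$ has an orthonormal basis of eigenvectors, the set $\Sigma(A)$ is closed, and*
$$\operatorname{spec}A\subset\{\pm d_l(A):1\le l\le\infty\}+\mathbb Z,\qquad d_l(A)\le l^{-1/p}\|e^{2\pi\mathrm iA}-I\|_p .$$
*If $A'$ is another such operator and $A-A'$ is bounded, then $|d_l(A)-d_l(A')|\le\|A-A'\|$.*

*Proof.* The operator $e^{2\pi\mathrm iA}-I$ is compact and normal. Its eigenspaces reduce $A$, and on each of them the spectrum of $A$ lies in a coset of $\mathbb Z$. This gives the eigenbasis. The identity $|e^{2\pi\mathrm i\alpha}-1|=2\sin(\pi\operatorname{dist}(\alpha,\mathbb Z))$ gives the inclusion and the bound on $d_l$. Modulo $\mathbb Z$, the set $\operatorname{spec}A\cup\{0\}$ is compact, so $\Sigma(A)$ is closed.

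Let $\operatorname{ang}$ be the geodesic distance on the unit sphere, so that $\|v-v'\|=2\sin(\frac12\operatorname{ang}(v,v'))$. The min–max principle for singular values reads
$$2\pi d_l(A)=\inf_{\operatorname{codim}E<l}\ \sup_{v\in E,\ \|v\|=1}\operatorname{ang}(e^{2\pi\mathrm iA}v,v).$$
The path $s\mapsto e^{2\pi\mathrm i(A+s(A'-A))}v$, $0\le s\le1$, lies on the sphere and has length at most $2\pi\|A-A'\|$. The triangle inequality gives the last claim. ∎

**Lemma 3.3.** *Let $A=T+N\ge\frac12$, $|\mathbf N|_{\mathcal M}\le2M$, $L\in\mathcal M$, $x\in\mathbb R$ and $0<\kappa\le1$. If $\operatorname{dist}(x,\Sigma(A))\ge\kappa$, then*
$$xS+[\mathbf A,S]=L\tag{3.3}$$
*has a unique bounded solution, and*
$$|S|_+\le C(1+|x|)\kappa^{-1}|L|_{\mathcal M}.$$
*The same holds for $x=0$ within the operators that are off-diagonal with respect to $X_0=\ell^2\times\ell^2$.*

*Proof.* Put $R=\Gamma_{\mathbf T}L$, so that $[\mathbf T,R]=\mathrm i(L-R)$. The substitution $S=-\mathrm iR+S'$ turns (3.3) into
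$$xS'+[\mathbf A,S']=L':=(1+\mathrm ix)R+\mathrm i[\mathbf N,R].$$
By (3.1), $|L'|_+\le C(1+|x|)|L|_{\mathcal M}$.

Following [4], choose $\phi\in L^1(\mathbb R)$ with $\int\phi(t)e^{-\mathrm its}dt=1/s$ for $|s|\ge1$. Such a function exists because a smooth extension of $1/s$ belongs to $H^1(\mathbb R)$. Set
$$S'=\int_{\mathbb R}\phi(\kappa t)\,e^{-\mathrm itx}e^{-\mathrm it\mathbf A}L'e^{\mathrm it\mathbf A}\,dt .$$
By (3.2) and Lemma 3.2, $\mathbf A$ has an eigenbasis. The matrix element of $S'$ between eigenvectors with eigenvalues $\alpha,\beta$ equals that of $L'$ divided by $x+\alpha-\beta$. This proves existence, and uniqueness is read off from the same matrix elements.

The graph norms of $A$, $\bar A$ and $T$ are equivalent, so $e^{\mathrm it\mathbf A}$ is bounded in $\mathcal B$ uniformly in $t$. Hence $|S'|_+\le C\kappa^{-1}|L'|_+$.

If $L$ is off-diagonal, so is $L'$. Then only pairs with $|\alpha-\beta|\ge1$ occur, and the same argument applies with $x=0$. ∎

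## 4. Poisson bracket and Hamiltonian flow

We write $\{f,g\}=\operatorname{ad}_gf=Df\cdot X_g$. For a jet $g$ with Fourier coefficients $\hat g(k)$, set
$$\|g\|_\sigma^+=\sum_k(1+|k|)e^{|k|\sigma}\big(|\hat g_\theta(k)|+|\hat g_r(k)|+\|\hat g_\zeta(k)\|_1+|\hat g_{\zeta\zeta}(k)|_+\big).$$
On $\mathcal O(\sigma,\frac12)$ we have $\|X_g\|\le C\|g\|^+_\sigma$. Below, $0<\delta\le1$ is such that the reduced domains are of the allowed form.

### 4.1. Poisson bracket

**Lemma 4.1.** *$[\{f,g\}]_{\sigma-\delta,\mu-\delta}\le C\delta^{-1}[f]_{\sigma,\mu}\|g\|_\sigma^+$.*

*Proof.* Put $S=\mathcal Jg_{\zeta\zeta}$. Differentiating $Df\cdot X_g$ gives
$$\nabla\{f,g\}=D(\nabla f)\cdot X_g-\sum_j\partial_{r_j}f\,\nabla\partial_{\theta_j}g+S^t\nabla f$$
and
$$\begin{aligned}\nabla^2\{f,g\}={}&D(\nabla^2f)\cdot X_g+\nabla^2f\,S+S^t\nabla^2f\\&-\sum_j\big(\partial_{r_j}f\,\partial_{\theta_j}g_{\zeta\zeta}+\nabla\partial_{r_j}f\otimes\nabla\partial_{\theta_j}g+\nabla\partial_{\theta_j}g\otimes\nabla\partial_{r_j}f\big).\end{aligned}$$
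Each term contains at most one derivative of one of the bounded holomorphic maps $f$, $\nabla f$, $\mathcal J\nabla^2f$. By Cauchy's estimate this derivative costs a factor $\delta^{-1}$. All terms of the Hessian except the first belong to $\mathcal M^+\subset\mathcal M$, by (3.1). The Lipschitz bounds follow from bilinearity. ∎

### 4.2. Hamiltonian flow

**Lemma 4.2.** *There is $C_1$ such that the following holds if $\epsilon:=C_1\delta^{-1}\|g\|_\sigma^+\le\frac12$. The time one flow $\Phi$ of $X_g$ is a symplectic map $\mathcal O(\sigma-\delta,\mu-\delta)\to\mathcal O(\sigma,\mu)$ with $\|\Phi-\mathrm{id}\|\le\epsilon\delta$. Every holomorphic $f$ on $\mathcal O(\sigma,\mu)$ satisfies*
$$f\circ\Phi=\sum_{j\ge0}\frac{\operatorname{ad}_g^jf}{j!},\qquad \frac1{j!}[\operatorname{ad}_g^jf]_{\sigma-\delta,\mu-\delta}\le\epsilon^j[f]_{\sigma,\mu}.$$

*Proof.* The bound on $X_g$ shows that the flow exists and stays in $\mathcal O(\sigma,\mu)$ for complex times $|t|<2$. The series is the Taylor series in $t$. For the estimate, apply Lemma 4.1 $j$ times with loss $\delta/j$, and use $j^j\le e^jj!$. ∎

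The series also applies to a normal form $h$, which is holomorphic on $\mathcal O(\sigma,\mu)$ although $[h]_{\sigma,\mu}$ may be infinite.

## 5. The KAM step

Throughout this section, $h$ is a normal form with $|\omega|+|\mathbf N|_{\mathcal M}\le2M$ and $A\ge\frac12$. We assume that, for some $K\geq1$ and $0<\kappa\le\frac12$, on the parameter set
$$\operatorname{dist}(k\cdot\omega,\Sigma(A))\ge\kappa\qquad\text{for }0<|k|\le K.\tag{5.1}$$
Let $\Pi_K$ be the truncation to the Fourier modes $|k|\le K$. For a jet $F$, let $\langle F\rangle$ be the $\theta$-average of its terms of the types $1$, $r$ and $zw$. If $F$ is real, then $h+\langle F\rangle$ is again a normal form.

### 5.1. Homological equation

Give $r$ degree two and $\zeta$ degree one.

**Lemma 5.1.** *For every jet $F$ there is a unique jet $g=\mathcal SF$ with $g=\Pi_Kg$, $\langle g\rangle=0$ and*
$$\{h,g\}+\Pi_KF=\langle F\rangle .$$
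*The linear map $\mathcal S$ preserves degree and reality, and $\|\mathcal SF\|_\sigma^+\le CK^{n+4}\kappa^{-2}[F]_{\sigma,\mu}$.*

*Proof.* Put $x=k\cdot\omega$ and $S=\mathcal J\hat g_{\zeta\zeta}(k)$, and note that $\mathcal J\mathbf A^t=-\mathbf A\mathcal J$. For $0<|k|\le K$, the equation for the $k$-th coefficients is
$$\mathrm ix\hat g_\theta=\hat F_\theta,\qquad \mathrm ix\hat g_r=\hat F_r,\qquad\mathrm i(x-\mathbf A^t)\hat g_\zeta=\hat F_\zeta,\qquad xS+[\mathbf A,S]=-\mathrm i\mathcal J\hat F_{\zeta\zeta}.$$
By (5.1), the first three equations are solved with a loss $C\kappa^{-1}$. For the third we use that the resolvent commutes with $\mathbf A^t$, and so has the same bound in the graph norm. The fourth is solved by Lemma 3.3, with a loss $CK\kappa^{-1}$.

For $k=0$, only the third equation and the off-diagonal part of the fourth remain. They are solvable because $A\ge\frac12$. Uniqueness implies that $\hat g_{\zeta\zeta}$ is symmetric and that reality is preserved.

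Write $\Delta$ for the difference between the values at $\rho$ and $\rho'$. Then $\Delta S$ solves (3.3) at $\rho$ with right side
$$-\mathrm i\mathcal J\Delta\hat F_{\zeta\zeta}-(k\cdot\Delta\omega)S(\rho')-[\Delta\mathbf N,S(\rho')].$$
By (3.1) and Lemma 3.3, the total loss is $CK^3\kappa^{-2}$. The other three equations are treated in the same way. Finally, the $k$-th coefficient of $F$ is bounded by $Ce^{-|k|\sigma}[F]_{\sigma,\mu}$, and the sum over $k$ costs $CK^{n+1}$. ∎

### 5.2. New Hamiltonian

Put $a=6(n+4)$.

**Lemma 5.2.** *Let $0<\delta\le\eta$, $\sigma_+=\sigma-\eta-5\delta>0$ and $\mu_+=\mu-5\delta\ge\frac18$. Let $f$ be real, with*
$$[f]_{\sigma,\mu}\le\varepsilon'\le1,\qquad [f^T]_{\sigma,\mu}\le\varepsilon .$$
*There is $C_0$ such that, if $\Theta:=C_0(K/\kappa\delta)^a$ satisfies $\Theta\varepsilon\le1$, then a real symplectic map $\Phi:\mathcal O(\sigma_+,\mu_+)\to\mathcal O(\sigma,\mu)$ gives $(h+f)\circ\Phi=h_++f_+$. Here $h_+$ is a normal form, and on $\mathcal O(\sigma_+,\mu_+)$*
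$$\|\Phi-\mathrm{id}\|+\|D\Phi-I\|+|\omega_+-\omega|+|\mathbf N_+-\mathbf N|_{\mathcal M}+[f_+-f]\le\Theta\varepsilon,\tag{5.2}$$
$$[f_+^T]\le\Theta\big(\varepsilon+e^{-K\eta/2}\big)\varepsilon,\qquad[h_+-h-\langle f^T\rangle]\le\Theta\varepsilon'\varepsilon.\tag{5.3}$$

*Proof.* Define $\mathcal KF=\{f^H,\mathcal SF\}^T$, and let $\Theta_0=CK^{n+4}\kappa^{-2}\delta^{-1}\geq1$ with $C$ large. By Lemmas 4.1 and 5.1, $\mathcal K$ has norm at most $\Theta_0\varepsilon'$, with a loss $\delta$ in the width of the strip.

All terms of $f^H$ have degree at least three, and the bracket lowers the sum of the degrees by two. So $\mathcal K$ strictly raises the degree, and $\mathcal K^3=0$. As in [6], we put
$$F=f^T+\mathcal Kf^T+\mathcal K^2f^T,\qquad g=\mathcal SF .$$
Then $F=f^T+\{f^H,g\}^T$. On the strip of width $\sigma-2\delta$,
$$[F]\le3\Theta_0^2\varepsilon,\qquad[F-f^T]\le2\Theta_0^2\varepsilon'\varepsilon,\qquad\|g\|^+\le3\delta\Theta_0^3\varepsilon .$$

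For large $C_0$, Lemma 4.2 applies to $g$. Let $\Phi$ be its time one flow, and set $h_+=h+\langle F\rangle$. Since $\{h,g\}=\langle F\rangle-\Pi_KF$, the Lie series gives
$$f_+=f^H+\{f^H,g\}^H+(1-\Pi_K)F+\{f^T,g\}+\sum_{j\ge2}\frac1{j!}\operatorname{ad}_g^{j-1}\big(\langle F\rangle-\Pi_KF+\{f,g\}\big).$$
We estimate the terms on $\mathcal O(\sigma_+,\mu_+)$.

- The first two have zero jet, and the second is bounded by $C\Theta_0^3\varepsilon$.
- The third is bounded by $C\sum_{|k|>K}e^{-|k|\eta}\Theta_0^2\varepsilon\le C\delta^{-n}e^{-K\eta/2}\Theta_0^2\varepsilon$.
- The last two are bounded by $C\Theta_0^6\varepsilon^2$, by Lemmas 4.1 and 4.2.

The bound on $D\Phi-I$ follows from Cauchy's estimate. Since $\Theta_0^6+\delta^{-n}\Theta_0^2\le C(K/\kappa\delta)^a$, we obtain (5.2) and (5.3). ∎

## 6. Iteration and convergence

In the setting of Theorem 2.1, put $b=12a(p+1)^2$ and
$$\varepsilon_m=\varepsilon^{(3/2)^m},\qquad\delta_m=\eta_m=\frac{\sigma2^{-m}}{100},\qquad K_m=\Big\lceil\frac2{\delta_m}\log\frac1{\varepsilon_m}\Big\rceil,\qquad\kappa_m=\varepsilon_m^{1/(4a)} .$$
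Starting from $\sigma_0=\sigma$ and $\mu_0=\frac14$, let $\sigma_{m+1}=\sigma_m-6\delta_m$ and $\mu_{m+1}=\mu_m-5\delta_m$. All the domains $\mathcal O_m=\mathcal O(\sigma_m,\mu_m)$ contain $\mathcal O(\sigma/2,1/8)$. If $\varepsilon_*$ is small, then for all $m$
$$\Theta_m:=C_0(K_m/\kappa_m\delta_m)^a\le\varepsilon_m^{-1/3}.$$

### 6.1. Iteration lemma

**Lemma 6.1.** *Start from $h_0+f_0=h+f$ and $\mathcal D_0=\mathcal D$. There are compact sets*
$$\mathcal D_{m+1}=\{\rho\in\mathcal D_m:\ \operatorname{dist}(k\cdot\omega_m,\Sigma(A_m))\ge\kappa_m\text{ for }0<|k|\le K_m\}$$
*and, for $\rho\in\mathcal D_{m+1}$, maps $\Phi_m:\mathcal O_{m+1}\to\mathcal O_m$ such that $(h_m+f_m)\circ\Phi_m=h_{m+1}+f_{m+1}$. We have $[f_m^T]_{\sigma_m,\mu_m}\le\varepsilon_m$, and the left side of (5.2) at step $m$ is at most $\varepsilon_m^{2/3}$.*

*Proof.* Suppose that $m$ steps have been made. Then
$$|\omega_m-\omega|+|\mathbf N_m-\mathbf N|_{\mathcal M}+[f_m-f]_{\sigma_m,\mu_m}\le\sum_{l<m}\varepsilon_l^{2/3}\le2\varepsilon^{2/3}.\tag{6.1}$$
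So the hypotheses of Lemma 5.2 hold on $\mathcal D_{m+1}$, with $\varepsilon'=1$. Since $e^{-K_m\eta_m/2}\le\varepsilon_m$, the new jet is bounded by $2\varepsilon_m^{5/3}\le\varepsilon_{m+1}$. ∎

### 6.2. Convergence

Let $\mathcal D_*=\bigcap\mathcal D_m$ and $\Phi^m=\Phi_0\circ\dots\circ\Phi_{m-1}$. The chain rule gives $\|D\Phi^m-I\|\le C\varepsilon^{2/3}$ on $\mathcal O_m$. Hence $\|\Phi^{m+1}-\Phi^m\|\le2\varepsilon_m^{2/3}$ on $\mathcal O_{m+1}$.

Thus $\Phi^m$ converges uniformly on $\mathcal O(\sigma/2,1/8)$ to a real analytic symplectic map $\Phi$. By Lemma 6.1, the sequences $\omega_m$, $N_m$ and $f_m$ converge as well, and $f_*^T=0$. This proves (2.2) and the estimates. For fixed $k\ne0$ and large $m$,
$$\operatorname{dist}(k\cdot\omega_*,\mathbb Z)\ge\kappa_m-2|k|\varepsilon_m^{2/3}>0 .$$

Let $\varpi$ be the symplectic form, normalized by $dH=\varpi(X_H,\cdot)$, and let $y(t)=(\theta+\omega_*t,0,0)$. By (2.2), every tangent vector $e\in\mathbb C^{2n}\times X_1$ satisfies
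$$d(h+f)(\Phi(y))\,D\Phi(y)e=\varpi(\dot y,e)=\varpi\big(\tfrac d{dt}\Phi(y),D\Phi(y)e\big).$$
Since $D\Phi(y)$ is onto, $\Phi(y(t))$ is a solution. Only the measure estimate remains.

## 7. Measure estimate

Here the constants may also depend on $\operatorname{diam}\mathcal D$.

**Lemma 7.1.** *For $m\ge0$ and $k\neq0$, the set*
$$\mathfrak R_k^m=\{\rho\in\mathcal D_m:\operatorname{dist}(k\cdot\omega_m,\Sigma(A_m))<\kappa_m\}$$
*has measure at most $C\gamma^{-1}\kappa_m^{1/(p+1)^2}$.*

*Proof.* Suppose that $k$ satisfies (A2)(a). The Hausdorff distance between the spectra of $A$ and $A_m$ is at most $\|A-A_m\|$. By (6.1) and $\varepsilon\le\varepsilon_*\gamma^b$,
$$\operatorname{dist}(k\cdot\omega_m,\Sigma(A_m))\ge\gamma|k|-6|k|\varepsilon^{2/3}\ge\gamma/2\ge\kappa_m .$$
So $\mathfrak R_k^m$ is empty.

Suppose now that $k$ satisfies (A2)(b). Write $d_l=d_l(A_m)$, so that $d_l\le Cl^{-1/p}$ by (3.2). Consider any function
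$$\varphi=k\cdot\omega_m\pm d_j\pm d_l,\qquad1\le j\le l\le\infty .$$
By Lemma 3.2 and (6.1), $\varphi$ increases in the direction $v$ at rate at least $\gamma|k|/2$. Also $|\varphi|\le C|k|$. By Fubini's theorem,
$$\operatorname{meas}\{\rho\in\mathcal D_m:\operatorname{dist}(\varphi,\mathbb Z)<s\}\le Cs/\gamma\qquad(s>0).\tag{7.1}$$

If $\rho\in\mathfrak R_k^m$, then $\operatorname{dist}(\varphi(\rho),\mathbb Z)<\kappa_m$ for one such $\varphi$. Put $y=\kappa_m^{1/(p+1)^2}$, $I_1=y^{-p}$ and $I_2=y^{-p(p+1)}$. There are three cases.

- If $j>I_1$, then $\operatorname{dist}(k\cdot\omega_m,\mathbb Z)<Cy$. This is one condition.
- If $j\le I_1$ and $l>I_2$, then $\operatorname{dist}(k\cdot\omega_m\pm d_j,\mathbb Z)<Cy^{p+1}$. There are at most $2I_1$ such conditions.
- If $j\le I_1$ and $l\le I_2$, we keep the original condition. There are at most $4I_1I_2$ of these.

By (7.1), the total measure is at most $C\gamma^{-1}(y+I_1y^{p+1}+I_1I_2\kappa_m)=3C\gamma^{-1}y$. ∎

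Since $\kappa_m^{1/(p+1)^2}=\varepsilon_m^{3/b}$, we conclude that, for small $\varepsilon_*$,
$$\operatorname{meas}(\mathcal D\setminus\mathcal D_*)\le C\gamma^{-1}\sum_mK_m^n\varepsilon_m^{3/b}\le\gamma^{-1}\varepsilon^{2/b}\le\varepsilon^{1/b}.$$
This completes the proof of Theorem 2.1. ∎

## 8. Proofs of the applications

Let $V\in\mathcal V$, and fix an integer $c$ with $H_V+c\ge2$. Since $e^{2\pi\mathrm iH_0}=I$, Lemmas 9.2 and 3.1(3) give
$$\mathcal E_V-I\in\mathfrak S_p,\qquad\mathcal E_V:=e^{2\pi\mathrm iH_V}.\tag{8.1}$$
Hence $H_V+c$ and $H_V'+c$ have eigenbases, in which they satisfy (2.1).

On $L^2(\mathbb R^2;\mathbb C^2)$, the operator $\mathbf H=\operatorname{diag}(H_V+c,-\bar H_V-c)$ is a bounded perturbation of $\mathbf H_0$. By Lemmas 9.2 and 3.1(2), every matrix valued function $F\in L^q\cap L^\infty$ satisfies
$$\|\Gamma_{\mathbf H}F\|_p\le C\|F\|_{L^q}.\tag{8.2}$$

### 8.1. Proof of Theorem 2.2

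**Step 1: coordinates.** Let $T=H_V'+c$, with eigenbasis $(e_l)$, and let $Q$ be the projection onto the span of the $e_l$. Rescale $u\mapsto\sqrt\nu\,u$ and add $c\int|u|^2$ to the Hamiltonian. The added term will be removed in Step 4. For $\xi\in\mathcal D=[1,2]^n$, write
$$u=\sum_j\sqrt{\xi_j+r_j}\,e^{-\mathrm i\theta_j}\psi_j+\sum_lz_le_l,\qquad \tilde u=\sum_j\sqrt{\xi_j+r_j}\,e^{\mathrm i\theta_j}\bar\psi_j+\sum_lw_l\bar e_l .$$
With $\mathbf 1=(1,\dots,1)$, the Hamiltonian becomes $h+f$, where
$$h=(\lambda+c\mathbf 1)\cdot r+\langle Tz,w\rangle,\qquad f=\frac{\varsigma\nu}2\int u^2\tilde u^2dx .$$

Let $\mathbf Q=\operatorname{diag}(Q,\bar Q)$. Identifying sequences with functions, we have
$$\mathcal J\nabla f=\mathrm i\varsigma\nu\,\mathbf Q\begin{pmatrix}-u^2\tilde u\\u\tilde u^2\end{pmatrix},\qquad\mathcal J\nabla^2f=\mathrm i\varsigma\nu\,\mathbf Q\begin{pmatrix}-2u\tilde u&-u^2\\\tilde u^2&2u\tilde u\end{pmatrix}\mathbf Q .$$
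By Lemma 9.1, the gradient lies in $X_1$ and the Hessian in $\mathcal B$. The projection $\mathbf Q$ commutes with $\mathbf H$, and $\mathcal H\subset L^{2q}$. So (8.2) shows that $\mathcal J\nabla^2f\in\mathcal M$. These maps are continuous polynomials in $(u,\tilde u)$, hence holomorphic, and for every $\sigma>0$
$$[f]_{\sigma,1/2}\le C\nu e^{4\sigma}.$$
Averaging over $\theta$ gives
$$\langle f^T\rangle=\varsigma\nu\,G\xi\cdot r+\nu\langle N_1z,w\rangle,\qquad N_1=2\varsigma\,Q\Big(\sum_j\xi_j|\psi_j|^2\Big)Q .\tag{8.3}$$

**Step 2: preliminary reduction.** The transversality constant $\gamma$ will be of order $\nu$, so the jet must first be made much smaller than $\nu^b$. We use the fact that $\sigma$ may be large.

Take $\sigma=\frac1{40}\log\frac1\nu$, so that $[f]_{\sigma,1/2}\le C\nu^{9/10}$. Since $\Sigma(T)=\Sigma(H_V')$ is closed, (2.3) gives a constant $0<\kappa\le\frac12$ with
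$$\operatorname{dist}\big(k\cdot(\lambda+c\mathbf 1),\Sigma(T)\big)\ge2\kappa\qquad(0<|k|\le K).$$
Put $m_0=\lceil3b\rceil$. We apply Lemma 5.2 $m_0$ times, with these $K$ and $\kappa$ and with
$$\delta=\frac1{20m_0},\qquad\eta=\frac\sigma{2m_0}.$$
Then $\Theta$ is independent of $\nu$, and $e^{-K\eta/2}\le\nu$ because $K\ge160m_0$.

By (5.2), the normal form and the perturbation change by $O(\nu^{9/10})$. So, for small $\nu$, condition (5.1) persists on all of $\mathcal D$, and we may take $\varepsilon'=O(\nu^{9/10})$ at every step. By (5.3), each step multiplies the bound on the jet by $O(\nu^{9/10})$.

We arrive at a Hamiltonian on $\mathcal O(1,1/4)$ with $[f]\le\frac12$ and $[f^T]\le\nu^{2b}$. By (5.2), (5.3) and (8.3), its normal form satisfies
$$\omega=\lambda+c\mathbf 1+\varsigma\nu G\xi+O(\nu^{9/5}),\qquad N=\nu N_1+O(\nu^{9/5}),\tag{8.4}$$
where the errors include the Lipschitz constants. The total transformation is $O(\nu^{9/10})$-close to the identity, together with its derivative.

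**Step 3: the assumptions of Theorem 2.1.** Conditions (A1) and (A3) hold uniformly in $\nu$. Put $\vartheta=(\sqrt n\,\|G^{-1}\|)^{-1}$ and $\gamma=\nu\vartheta/4$. For $0<|k|\le K$ and small $\nu$, condition (A2)(a) follows from (5.1).

For $|k|>K$, let $v$ be the unit vector in the direction of $\varsigma Gk$. By (8.4), $k\cdot\omega$ increases along $v$ at rate at least
$$\nu\vartheta|k|-C\nu^{9/5}|k|\ge\tfrac34\nu\vartheta|k| .$$
On the other hand, (8.4) and the choice of $K$ give
$$2\Lambda\le4\nu\Psi+C\nu^{9/5}\le5\nu\Psi\le\tfrac12\nu\vartheta|k| .$$
So (A2)(b) holds. For small $\nu$ we have $\nu^{2b}\le\varepsilon_*\gamma^b$. Theorem 2.1 applies with $\varepsilon=\nu^{2b}$, and the excluded set has measure at most $\nu^2$.

**Step 4: removal of $c$.** Up to a constant, $\int|u|^2$ equals $\mathcal I=\sum r_j+\langle z,w\rangle$. Its flow is
$$(\theta,r,z,w)\mapsto(\theta+s\mathbf 1,\,r,\,e^{-\mathrm is}z,\,e^{\mathrm is}w).$$
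It preserves $f$ and every normal form. It also commutes with taking jets and brackets, with $\Pi_K$ and $\langle\cdot\rangle$, and, by uniqueness, with $\mathcal S$.

By induction, every generator $g$ is invariant under this flow, so every transformation preserves $\mathcal I$. Subtracting $c\,\mathcal I$ therefore only replaces $\omega_*$ by $\omega_*-c\mathbf 1$ and $T+N_*$ by $T+N_*-c$ in (2.2). Undoing the scaling gives the tori, and the stated estimates follow from Steps 2 and 3. ∎

### 8.2. Proof of Theorem 2.3

**Openness.** Condition (2.3) involves only the spectrum of $\mathcal E_V$. It implies that the numbers $e^{2\pi\mathrm i\lambda_j}$ are simple isolated eigenvalues of $\mathcal E_V$.

We have $\|\mathcal E_V-\mathcal E_{V'}\|\le2\pi\|V-V'\|_{L^\infty}$. So these eigenvalues depend continuously on $V$, and so does the rest of the spectrum in the Hausdorff distance. The normalized eigenfunctions can be chosen continuous in $\mathcal H\subset L^4\cap L^\infty$. Hence $G$ and $\Psi$ are continuous, and admissibility persists with the same $K$.

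**Density.** We add to $V$ a sum of $n$ small Gaussian bumps placed far apart.

*Step 1: one bump.* Let $\varphi_{lm}$, $l,m\ge0$, be the standard Landau basis. The function $\varphi_{lm}$ has $H_0$-eigenvalue $l+1$ and angular momentum $m-l$. It is an eigenfunction of $-\Delta+|x|^2/4$ with eigenvalue $l+m+1$, so the virial identity gives $\int|x|^2|\varphi_{lm}|^2=2(l+m+1)$. The functions
$$w_{lm}(s)=\int e^{-s|x|^2}|\varphi_{lm}|^2dx$$
are analytic for $s>-\frac12$, with $w_{lm}(0)=1$ and $w_{lm}'(0)=-2(l+m+1)$.

Let $k\in\mathbb Z\setminus\{0\}$, $\iota,\iota'\in\{0,\pm1\}$ and $(l,m),(l',m')\ne(0,0)$. We claim that the combination
$$kw_{00}+\iota w_{lm}+\iota'w_{l'm'}\tag{8.5}$$
does not vanish identically. Otherwise its value and derivative at zero would give
$$k+\iota+\iota'=0,\qquad\iota(l+m)+\iota'(l'+m')=0 .$$
The second equation forces $\iota=-\iota'$, and then $k=0$, a contradiction. We can therefore fix $s>0$ at which none of the countably many combinations (8.5) vanishes. Put $\chi=e^{-s|x|^2}$.

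In each angular momentum sector, $H_0$ has compact resolvent and simple eigenvalues with gaps equal to one. So for $|\rho|<\frac12$, the eigenvalues of $H_{\rho\chi}$ are analytic functions $E_{lm}(\rho)$, with $E_{lm}(0)=l+1$ and $E_{lm}'(0)=w_{lm}(s)$.

*Step 2: infinitely distant bumps.* For $\rho\in(-\frac12,\frac12)^n$, let $V_0=V$ and $V_j=\rho_j\chi$ for $1\le j\le n$. Consider
$$H^\infty=\bigoplus_{j=0}^nH_{V_j}.$$
Select the eigenvalues $\lambda_j=E_{00}(\rho_j)$, with normalized eigenfunctions $\phi_j$. Let $(H^\infty)'$ be the restriction of $H^\infty$ to the complement of these eigenfunctions.

A resonance $k\cdot\lambda\in\Sigma((H^\infty)')$ with $k\ne0$ is one of countably many analytic equations in $\rho$. Indeed, by (8.1) the spectrum of $H_V$ is countable, and each remaining spectral point is an integer or some $E_{lm}(\rho_j)$ with $(l,m)\ne(0,0)$. If $k_j\ne0$, the $\rho_j$-derivative of such an equation at $\rho=0$ has the form (8.5), and is not zero. So each equation defines a null set. We fix an arbitrarily small $\rho$ such that
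$$k\cdot\lambda\notin\Sigma((H^\infty)')\qquad\text{for all }k\ne0.\tag{8.6}$$

*Step 3: finite distance.* Let $\tau_j$ be the magnetic translation by $(jR,0)$. It is unitary, commutes with $H_0$, and translates multiplication operators. Put
$$V^R=\sum_{j=0}^n\tau_jV_j\tau_j^*,$$
so that $\|V^R-V\|_{\mathcal V}\le C|\rho|$. For $j\ne l$ and $R\to\infty$, we have $\tau_j^*\tau_l\to0$ weakly and $V_j\tau_j^*\tau_l\to0$ strongly.

Write $V_j(t)=e^{\mathrm itH_0}V_je^{-\mathrm itH_0}$, and likewise for $V^R$. The operators $C_j(t)=e^{\mathrm itH_0}e^{-\mathrm itH_{V_j}}-I$ are compact, by Lemmas 9.2 and 3.1(3). They satisfy $\mathrm i\dot C_j=V_j(t)(I+C_j)$. Hence $Z=I+\sum_j\tau_jC_j\tau_j^*$ satisfies
$$\mathrm i\dot Z-V^R(t)Z=-\sum_{j\ne l}\tau_jV_j(t)\tau_j^*\tau_lC_l(t)\tau_l^* .$$
The right side is uniformly bounded. By compactness of $C_l(t)$, it tends to zero in norm for each $t$. Duhamel's formula at $t=-2\pi$ and dominated convergence give
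$$\Big\|\mathcal E_{V^R}-I-\sum_j\tau_j(\mathcal E_{V_j}-I)\tau_j^*\Big\|\to0 .$$

Approximate each $\mathcal E_{V_j}-I$ by its restriction to a finite sum $Y_j$ of eigenspaces, with $\phi_j\in Y_j$ for $j\ge1$. The spaces $\tau_jY_j$ become orthogonal as $R\to\infty$. So the map $(u_j)\mapsto\sum\tau_ju_j$ on $\bigoplus Y_j$ is within $o(1)$ of an isometry, which extends to a unitary map $\bigoplus_{j=0}^nL^2\to L^2$. Letting the $Y_j$ grow slowly with $R$, we obtain unitary maps $\mathcal W_R$ with
$$\|\mathcal W_R^*\,\mathcal E_{V^R}\mathcal W_R-e^{2\pi\mathrm iH^\infty}\|\to0,\qquad\|\mathcal W_R\phi_j-\tau_j\phi_j\|_{L^2}\to0 .$$

By (8.6), each $e^{2\pi\mathrm i\lambda_j}$ is a simple isolated eigenvalue of $e^{2\pi\mathrm iH^\infty}$. So $\mathcal E_{V^R}$ has simple eigenvalues converging to these numbers, with unit eigenvectors $\psi_j^R=\tau_j\phi_j+o(1)$ in $L^2$. The rest of its spectrum converges to the rest of the spectrum of $e^{2\pi\mathrm iH^\infty}$.

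By simplicity, $\psi_j^R$ is an eigenfunction of $H_{V^R}$. Since $(H_{V^R}-\lambda_j)\tau_j\phi_j\to0$ in $L^2$, its eigenvalue tends to $\lambda_j$. It follows that $\psi_j^R-\tau_j\phi_j\to0$ in $\mathcal H$.

Consequently $G\to\operatorname{diag}(\|\phi_j\|_{L^4}^4)$ and $\Psi$ stays bounded. We can thus choose $K$ independently of large $R$. By (8.6) and the convergence of the spectra, (2.3) holds for this $K$ once $R$ is large. So $V^R$ has an admissible $n$-tuple, which proves density. The last assertion of the theorem follows from Baire's theorem and Theorem 2.2. ∎

### 8.3. Proof of Theorem 2.4

Take $T=H_V+c$, $\rho=\omega$, $N=0$ and $f=\varepsilon\langle W(\theta)z,w\rangle$. By Lemma 9.1 and (8.2), $[f]_{\sigma,1/4}\le C\varepsilon$ for some $\sigma>0$. Condition (A2)(b) holds for all $k\neq0$, with $v$ parallel to $k$ and $\gamma=n^{-1/2}$. So the iteration of Section 6 applies.

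Hamiltonians of the form $\langle F(\theta)z,w\rangle$ are closed under brackets and under $\mathcal S$. Therefore $\omega_m=\omega$, and
$$f_m=f_m^T=\langle F_m(\theta)z,w\rangle,\qquad g_m=\langle S_m(\theta)z,w\rangle,$$
with $S_m(\theta)$ self-adjoint for real $\theta$. The flow of $g_m$ fixes $\theta$ and maps $z$ to $e^{-\mathrm iS_m(\theta)}z$. Taking into account its action on $r$, the identity in Lemma 6.1 becomes
$$e^{\mathrm iS_m}(A_m+F_m)e^{-\mathrm iS_m}-\mathrm ie^{\mathrm iS_m}\,\omega\cdot\partial_\theta e^{-\mathrm iS_m}=A_{m+1}+F_{m+1}\qquad\text{on }D(T).$$

Since $\|g_m\|^+\le C\varepsilon_m^{2/3}$, the product $\mathcal U=e^{-\mathrm iS_0}e^{-\mathrm iS_1}\cdots$ converges in $\mathcal L(L^2)\cap\mathcal L(\mathcal H)$, uniformly on a complex strip. As $F_m\to0$, we get
$$\mathcal U^*(T+\varepsilon W)\mathcal U-\mathrm i\,\mathcal U^*\omega\cdot\partial_\theta\mathcal U=T+N_* .$$
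This is the reduction, with $H_*=H_V+N_*$. By (3.2) and Lemma 3.2, $H_*$ has an eigenbasis. The group $e^{-\mathrm itH_*}$ preserves the graph norm of $H_*$, which is equivalent to the norm of $\mathcal H$. The remaining assertions follow. ∎

## 9. Appendix

**Lemma 9.1.** *We have $\mathcal H\subset L^2\cap L^\infty$ and $\|u_1\bar u_2u_3\|_{\mathcal H}\le C\prod_j\|u_j\|_{\mathcal H}$. Multiplication by a function in $W^{2,\infty}$ is bounded on $\mathcal H$.*

*Proof.* Since $[D_1,D_2]=\mathrm i$, the operator $H_0$ is a harmonic oscillator in $D_1,D_2$. Hence $\|u\|_{\mathcal H}$ is equivalent to $\sum_{|\alpha|\le2}\|D^\alpha u\|_{L^2}$.

The diamagnetic inequality $|\nabla|u||\le|Du|$ gives $|D_ju|\in H^1\subset L^4$, and then $|u|\in W^{1,4}\subset L^\infty$. The product estimates follow from Hölder's inequality and the rules
$$D(u_1\bar u_2u_3)=(Du_1)\bar u_2u_3-u_1\overline{Du_2}\,u_3+u_1\bar u_2Du_3,\qquad D(Wu)=WDu-\mathrm i(\nabla W)u,$$
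each applied twice. ∎

The next estimate is a dual Strichartz inequality of the kind proved in [7] for the Laplacian and in [9, 17] for the twisted Laplacian. We include a proof of the form that we use.

**Lemma 9.2.** *Let $2\le q<\infty$, and let $F\in L^q\cap L^\infty$ be a $2\times2$ matrix valued function on $\mathbb R^2$. Then*
$$\|\Gamma_{\mathbf H_0}F\|_{2q}\le C\|F\|_{L^q}.$$
*In particular, $\|\Gamma_{H_0}V\|_{2q}\le C\|V\|_{L^q}$ for scalar $V\in\mathcal V$.*

*Proof.* Put $p=2q$ and write $F=\phi F_0\phi$, where $\phi=|F|^{1/2}$ and $|F_0|\le1$. Define
$$(\mathcal Au)(t)=e^{-t/2}\phi\,e^{-\mathrm it\mathbf H_0}u,$$
an operator from $L^2_x$ to $L^2(\mathbb R_+;L^2_x)$. Then $\Gamma_{\mathbf H_0}F=\mathcal A^*F_0\mathcal A$. By Hölder's inequality in Schatten classes, $\|\Gamma_{\mathbf H_0}F\|_p\le\|\mathcal A\mathcal A^*\|_p$.

For $l\geq0$, let $Z_l(\phi,\phi')$ be the operator with kernel
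$$e^{-(t+s)/2}\,\phi\,e^{-\mathrm i(t-s)\mathbf H_0}\phi',$$
restricted to the set $2^{-l-1}<|\sin\frac{t-s}2|\le2^{-l}$. Then $\mathcal A\mathcal A^*=\sum_{l\ge0}Z_l(\phi,\phi)$. Schur's test in the time variables gives
$$\|Z_l\|\le C2^{-l}\|\phi\|_{L^\infty}\|\phi'\|_{L^\infty}.$$
By Mehler's formula (see [2]), the integral kernels of $e^{-\mathrm itH_0}$ and $e^{\mathrm it\bar H_0}$ have modulus $(4\pi|\sin(t/2)|)^{-1}$. Hence
$$\|Z_l\|_2\le C2^{l/2}\|\phi\|_{L^2}\|\phi'\|_{L^2}.$$
Bilinear complex interpolation yields
$$\|Z_l\|_p\le C2^{l(3/p-1)}\|\phi\|_{L^p}\|\phi'\|_{L^p}.$$
This is summable because $p\ge4$. Since $\|\phi\|_{L^p}^2=\|F\|_{L^q}$, the lemma follows. ∎

For comparison, the effect of a static potential on the high Landau clusters is described in [13]. Those asymptotics are not needed here, since (8.1) suffices.
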